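\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lr}{\longleftrightarrow}
\newcommand{\gh}{\mathfrak{g}}
\newcommand{\fr}{\mathrm{f}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hm}{\operatorname{hm}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\title{Conformal covariance of spin correlations\\ in the 2D critical random-bond Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

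\begin{document}
\maketitle

\begin{abstract}
We consider the critical Ising model on the square lattice with independent random couplings whose law does not depend on the mesh. For weak symmetric two-valued disorder, we prove that all quenched spin correlations converge to the conformally covariant correlations of the pure Ising model, once each spin is divided by its own local magnetization. With deterministic normalizations, all disorder moments of the correlations converge as well, and the quenched magnetization field converges to the pure Ising field. Our only input on the disordered model is a recent theorem on the convergence of one FK interface to $\SLE_{16/3}$. We show that, for arbitrary ferromagnetic couplings, this convergence alone determines the spin correlations.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and motivation}

The spin correlations of the critical Ising model on $\Z^2$ have conformally covariant scaling limits~\cite{CHI15,CHI21}, and the rescaled spins converge to a random distribution, the magnetization field~\cite{CGN}. It is a long-standing question whether these limits survive when the couplings are random.

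Bond disorder in the planar Ising model is the marginal case of the Harris criterion~\cite{Harris}. Dotsenko and Dotsenko~\cite{DD} predicted that it changes the decay of spin correlations drastically. Shalaev, Shankar and Ludwig~\cite{Shalaev,Shankar,Ludwig} argued instead that the model is still described by the Ising conformal field theory, with logarithmic corrections that differ from one disorder moment to the next.

Rigorous results are mostly recent. Chayes and Shtengel~\cite{CS} proved that the magnetization vanishes at self-dual points. Mahfouf~\cite{Mah1} and Av\'erous and Mahfouf~\cite{AM} treated interfaces and crossings when the disorder vanishes with the mesh. For fixed weak disorder, preprints of OpenAI prove that a single spin interface converges to $\SLE_3$~\cite{OAIspin} and a single FK interface to $\SLE_{16/3}$~\cite{OAIFK}. Another one shows, assuming certain estimates for the pure model, that the relative second moment of the two-point function at distance $r$ grows like $(\log r)^{1/4+o(1)}$~\cite{OAIlog}. Limits of spin correlations are known for weak \emph{deterministic} perturbations~\cite{OAIdet} and for doubly periodic graphs~\cite{Mah2}. To our knowledge, they have not been identified for fixed disorder, and neither has the limit of the field. We identify both.

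Our starting point is the geometric approach of Camia and Feng~\cite{CF}, which builds on~\cite{GPS,Camia}. A coupling of measures conditioned on a one-arm event separates a spin correlation into a microscopic factor for each point and a macroscopic quantity that can be read from the FK loops. This is well suited to disorder, because the microscopic factors never have to be computed, and so they may be random.

The argument of~\cite{CF} uses the scaling limit of \emph{all} FK loops. The usual route from one interface to all loops needs crossing estimates in rough domains with unfavorable boundary conditions (see~\cite{KS16,KS19} and the discussion in~\cite{CW}). We take a different route. Changing the boundary condition on an arc of harmonic measure $1/N$ creates an interface, which reaches the bulk with probability of order $N^{-1/2}$. We show, for a suitable arc, that the same change affects the spins in the bulk only by $O(N^{-1})$. The gap between these two orders gives a maximum principle for the difference between the disordered and the pure model. The estimate plays the role of the Neumann condition in the computation of the one-arm exponent in~\cite{LSW}. We derive it from correlation inequalities, for any couplings and any boundary shape. For the pure model and straight boundaries, a sharper estimate is obtained from Pfaffian formulas in~\cite{OAIFK}.

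\subsection{Random-bond Ising model}

For $a>0$ and a bounded set $\Omega\subset\C$, let $\Omega^a$ be the union of the closed faces of $a\Z^2$ contained in $\overline\Omega$, viewed as a graph. Let $\partial\Omega^a$ be the set of vertices on its boundary. Given couplings $J_e>0$, which include the inverse temperature, the Ising model gives $\sigma$ the weight $\exp(\sum_{e=xy}J_e\sigma_x\sigma_y)$. We write $\la\cdot\ra^b_\Omega$ for the expectation with plus ($b=+$) or free ($b=\fr$) boundary condition, and $\la\cdot\ra^b_\C$ for its infinite-volume limit. The \emph{pure model} has $J_e\equiv\frac12\log(1+\sqrt2)$. In the \emph{random-bond model} the $J_e$ are i.i.d., with a law independent of $a$. We denote probability and expectation over the couplings by $\bP$ and $\bE$.

A \emph{polygon} is a Jordan domain bounded by finitely many horizontal and vertical segments. A \emph{marked polygon} $(P,W)$ is a polygon with a nontrivial proper closed boundary arc $W$. Let $\phi^W_P$ be the FK measure on $P^a$, with cluster weight $2$ and edge weights $1-e^{-2J_e}$, that is wired on the lattice approximation of $W$ and free elsewhere. The interface $\gamma^a$ separates the cluster of the wired arc from the dual cluster of the free arc. Curves are compared in the uniform metric modulo increasing reparametrization. We work under the following assumption.

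\begin{quote}
\textbf{(SLE)} For every marked polygon, the law of $\gamma^a$ given the couplings converges weakly as $a\to0$, in $\bP$-probability, to that of chordal $\SLE_{16/3}$.
\end{quote}

\begin{theorem}[{\cite[Theorem 1.1]{OAIFK}}]\label{thm:input}
Let $\xi_e$ be independent fair signs, and let $\beta_c(\varepsilon)$ be the threshold for spontaneous magnetization with bonds $1+\varepsilon\xi_e$. There is $\varepsilon_0>0$ such that, for every fixed $0<\varepsilon<\varepsilon_0$, the couplings $J_e=\beta_c(\varepsilon)(1+\varepsilon\xi_e)$ satisfy \textup{(SLE)}.
\end{theorem}

Theorem~\ref{thm:input} comes from a preprint, and we use it as a black box. Our results are proved for every i.i.d.\ law satisfying (SLE). By Theorem~\ref{thm:input}, they apply to weak two-valued disorder at the critical temperature.

\subsection{Quenched spin correlations}

Let $\Omega$ be a bounded Jordan domain, $\varphi$ a conformal map from $\Omega$ onto the upper half-plane, and $\rad(z,\Omega)$ the conformal radius. For distinct $z_1,\dots,z_n\in\Omega$, set
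\begin{equation}\label{eq:F}
F^b_\Omega(z_1,\dots,z_n)=\prod_{j}\rad(z_j,\Omega)^{-\frac18}\;
\Bigg|2^{-n}\sum_{t\in\{\pm1\}^n}c_b(t)\prod_{j<k}
\bigg|\frac{\varphi(z_j)-\varphi(z_k)}{\varphi(z_j)-\overline{\varphi(z_k)}}\bigg|^{t_jt_k/2}\Bigg|^{\frac12},
\end{equation}
where $c_+(t)=1$ and $c_\fr(t)=t_1\cdots t_n$. These are the correlation functions of the pure model. They are conformally covariant with weight $1/8$ at each point. Let $F^b_\C$ be the limit of $F^b_{B_M(0)}$ as $M\to\infty$, where $B_r(z)$ is the disc of radius $r$ about $z$. This limit does not depend on $b$, and $F^b_\C(z_1,z_2)=2^{-1/2}|z_1-z_2|^{-1/4}$.

For $x\in a\Z^2$, define the \emph{local magnetization}
\[
\pi^a_r(x):=\la\sigma_x\ra^+_{B_r(x)},\qquad \pi^a(x):=\pi^a_1(x),
\]
with $\pi_r^a(x)=1$ if $x$ is not an interior vertex of $B_r(x)^a$. In the theorems below, $\Omega$ is a bounded Jordan domain or $\C$, and $b\in\{+,\fr\}$.

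\begin{theorem}\label{thm:quenched}
Assume \textup{(SLE)}. For every $n\ge1$ and every compact set $\mathcal K$ of $n$-tuples of distinct points of $\Omega$,
\[
\max_{(x_1,\dots,x_n)\in\mathcal K\cap(a\Z^2)^n}
\bigg|\frac{\la\sigma_{x_1}\cdots\sigma_{x_n}\ra^b_\Omega}{\pi^a(x_1)\cdots\pi^a(x_n)}-F^b_\Omega(x_1,\dots,x_n)\bigg|\longrightarrow0
\quad\text{in $\bP$-probability.}
\]
\end{theorem}

Thus the disorder enters the limit only through one factor for each spin. In particular, $\la\sigma_{x_1}\cdots\sigma_{x_n}\ra^+_\Omega/\prod_j\la\sigma_{x_j}\ra^+_\Omega$ has a deterministic, conformally invariant limit when $\Omega$ is bounded.

We deduce Theorem~\ref{thm:quenched} from a deterministic statement. Consider a sequence of meshes $a\to0$ and, for each of them, arbitrary positive couplings on $a\Z^2$. Call this sequence \emph{admissible} if there is a countable dense set $T\subset\mathbb R$ such that $\gamma^a$ converges in law to $\SLE_{16/3}$ in every marked polygon whose corners and marked points have coordinates in $T$.

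\begin{theorem}\label{thm:det}
For admissible couplings and vertices $z^a_j\to z_j$, where $z_1,\dots,z_n\in\Omega$ are distinct,
\[
\lim_{a\to0}\frac{\la\sigma_{z_1^a}\cdots\sigma_{z_n^a}\ra^b_\Omega}{\pi^a(z^a_1)\cdots\pi^a(z_n^a)}=F^b_\Omega(z_1,\dots,z_n).
\]
\end{theorem}

\subsection{Disorder moments and the magnetization field}

For $p>0$, let $\vartheta_p(R):=\bE[\pi^1_R(0)^p]$, and write $\vartheta=\vartheta_1$. Note that $\bE[\pi^a_r(x)^p]=\vartheta_p(r/a)$.

\begin{theorem}\label{thm:moments}
Assume \textup{(SLE)} and let $p>0$. Then $\vartheta_p(\lambda R)/\vartheta_p(R)\to\lambda^{-p/8}$ as $R\to\infty$, for every $\lambda>0$. For points as in Theorem~\ref{thm:det},
\[
\lim_{a\to0}\vartheta_p(1/a)^{-n}\,\bE\Big[\big(\la\sigma_{z_1^a}\cdots\sigma_{z_n^a}\ra^b_\Omega\big)^p\Big]=F^b_\Omega(z_1,\dots,z_n)^p .
\]
\end{theorem}

For example, on $\Z^2$ we get $\bE[\la\sigma_0\sigma_x\ra^p]\sim2^{-p/2}\vartheta_p(|x|)^2$ as $|x|\to\infty$, uniformly in the direction of $x$.

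The local factors are not expected to concentrate~\cite{Ludwig,OAIlog}. They nevertheless average out in the magnetization field. For a continuous function $g$ with compact support in $\Omega$, set
\[
\Phi^a(g):=\frac{a^2}{\vartheta(1/a)}\sum_{x\in a\Z^2}g(x)\sigma_x .
\]
Let $\Phi$ be the magnetization field of the pure model~\cite{CGN}, normalized so that its moments are $\E[\Phi(g)^n]=\int F^b_\Omega(z_1,\dots,z_n)\prod_jg(z_j)\,dz_j$.

\begin{theorem}\label{thm:field}
Assume \textup{(SLE)}. For every such $g$ and every $n\ge1$,
\[
\la\Phi^a(g)^n\ra^b_\Omega\to\E[\Phi(g)^n]\ \text{ in }L^1(\bP),\qquad
\la e^{\Phi^a(g)}\ra^b_\Omega\to\E[e^{\Phi(g)}]\ \text{ in $\bP$-probability}.
\]
Consequently, the quenched law of $(\Phi^a(g_1),\dots,\Phi^a(g_k))$ converges weakly, in $\bP$-probability, to the law of $(\Phi(g_1),\dots,\Phi(g_k))$.
\end{theorem}

In particular, the susceptibility and the Binder ratio of the smeared magnetization are self-averaging, and the Binder ratio converges to its pure value.

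\subsection{Organization of the rest of the paper and outlook}

Section~\ref{sec:pre} lists the known results that we use and derives crossing estimates from admissibility. Section~\ref{sec:arcs} contains the estimates on short arcs and describes the model after an interface has been revealed. Theorems~\ref{thm:quenched} and~\ref{thm:det} are proved in Section~\ref{sec:quenched}, and Theorems~\ref{thm:moments} and~\ref{thm:field} in Section~\ref{sec:avg}.

We do not determine the slowly varying function $R^{p/8}\vartheta_p(R)$, which according to~\cite{Ludwig} should grow like $(\log R)^{p(p-1)/16}$. We also do not treat the energy field. Any extension of Theorem~\ref{thm:input} to other i.i.d.\ laws would extend all our results to those laws.

\section{Preliminaries}\label{sec:pre}
\subsection{Correlation inequalities}

We write $\Lambda_r(z)=z+[-r,r]^2$, and $\dist$ denotes the supremum distance. A spin is \emph{pinned} if it is set to $+1$. In the FK model all pinned vertices are identified with one vertex $\gh$. Edges between pinned vertices count as open, and absent edges count as closed. We write $\mu^+_P,\mu^\fr_P,\mu^W_P$ for the Ising measures on $P^a$ that pin the whole boundary, nothing, or the arc $W$, and $\phi^+_P,\phi^\fr_P,\phi^W_P$ for the FK measures.

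By the Edwards--Sokal coupling, $\la\sigma_A\ra=\phi(\cF_A)$, where $\sigma_A=\prod_{x\in A}\sigma_x$. Here $\cF_A$ is the increasing event that every cluster not containing $\gh$ contains an even number of points of $A$. We freely use the FKG inequality, the Markov property and the comparison of boundary conditions~\cite{Grimmett}. We also use Griffiths' inequalities: $\la\sigma_A\sigma_B\ra\ge\la\sigma_A\ra\la\sigma_B\ra$, and $\la\sigma_A\ra$ increases when spins are pinned, edges are added or couplings are raised.

Two further inequalities hold on every finite ferromagnetic graph. Let $\la\cdot\ra_h$ denote the model in the external field $h$. For $h\ge0$ and $g$ with values in $[-\infty,\infty]$,
\begin{align}
\partial_{h_x}\partial_{h_y}\la\sigma_o\ra_h&\le0, \label{eq:GHS}\\
\la\sigma_o\ra_{g+h}-\la\sigma_o\ra_{g-h}&\le\la\sigma_o\ra_{h}-\la\sigma_o\ra_{-h}. \label{eq:DSS}
\end{align}
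The first is the GHS inequality~\cite{GHS}. The second is due to Ding, Song and Sun~\cite[Theorem 1.1]{DSS}.

\subsection{Scaling limits of the pure model}

\begin{theorem}\label{thm:pure}
The following hold for the pure model.
\begin{enumerate}
\item[(1)] \textup{\cite{CDHKS}} It is admissible, along any sequence of meshes and for any $T$.
\item[(2)] \textup{\cite{CHI15,CHI21}} The conclusion of Theorem~\ref{thm:det} holds.
\item[(3)] \textup{\cite{KS16,KS19}} Under $\phi^+_P$, the collection of loops separating clusters from dual clusters converges in law to a conformally invariant limit. The topology is given by the Hausdorff distance induced by the uniform metric on loops.
\end{enumerate}
\end{theorem}

We need one consequence of (3). Fix $z\in P$. Up to $O(a)$, the distance from $z$ to the cluster of $\gh$ is the largest distance from $z$ to a loop that winds around $z$. This is a continuous function of the collection of loops. Hence it converges in law to $D_P$, where for a Jordan domain $U\ni z$ we set
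\[
D_U:=\dist\big(z,\C\setminus\psi_U(O)\big).
\]
Here $\psi_U$ maps the unit disc conformally onto $U$, with $\psi_U(0)=z$ and $\psi_U'(0)>0$. The random set $O$ is the component of $0$ in the complement of the outermost loop around $0$, for the limiting ensemble in the disc.

Both the law of $D_U$ and $F^b_U$ are continuous under Carath\'eodory convergence of $U$. Every Jordan domain is a Carath\'eodory limit of polygons, from the inside and from the outside.

\subsection{Estimates for $\SLE_{16/3}$}

Let $\gamma$ be $\SLE_{16/3}$ in $(P,W)$, with law $\PP$. A \emph{bubble} is a component $U$ of $P\setminus\gamma$. Set $b(U)=+$ if $U$ is on the side of $W$, meaning that the loop formed by $\gamma$ and $W$ winds around it. Otherwise set $b(U)=\fr$. Let $U_z$ be the bubble containing $z$, and let $\hm(z,\cdot)$ be harmonic measure in $P$.

\begin{lemma}\label{lem:SLE}
Let $z\in P$ and $\theta=\min\{\hm(z,W),1-\hm(z,W)\}$. With universal constants:
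\begin{enumerate}
\item[(1)] \textup{\cite{Beffara,LW}} $\PP[\rad(z,U_z)\le r\rad(z,P)]\asymp r^{1/3}\theta^{1/2}$ for $0<r\le1/2$;
\item[(2)] \textup{\cite{Schramm}} $\PP[b(U_z)=+]\le C\hm(z,W)^{1/2}$;
\item[(3)] almost surely $z\notin\gamma$ and $U_z$ is a Jordan domain.
\end{enumerate}
\end{lemma}

The Jordan property is a standard consequence of SLE duality~\cite{Dubedat,MS}; compare the proof of the corresponding fact for CLE in~\cite{DM}. Since $1/3>1/8$, items (1) and (2) give
\begin{equation}\label{eq:dob}
\E\big[\rad(z,U_z)^{-1/8};\,b(U_z)=+\big]\le C\rad(z,P)^{-1/8}\hm(z,W)^{1/2}.
\end{equation}

\subsection{Crossing estimates and spatial mixing}

Until the end of Section~\ref{sec:quenched} we fix admissible couplings, and all polygons have coordinates in $T$. Estimates hold for $a$ small enough. The threshold may depend on the macroscopic data, but the constants $c,C$ depend only on what is indicated. Everything applies also to the pure model along the same meshes.

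Let $\cO_{r,R}(z)$ be the event that an open circuit in $\Lambda_R(z)\setminus\Lambda_r(z)$ surrounds $z$, and let $\cO^*_{r,R}(z)$ be the same event for dual circuits.

\begin{lemma}\label{lem:RSW}
For $0<r<R$, each of $\cO_{r,R}(z)$ and $\cO_{r,R}^*(z)$ has probability at least
\[
\max\{c(R/r),\,1-C(r/R)^c\},
\]
for any boundary condition on the annulus. Likewise, a rectangle at positive distance from the boundary has an open crossing with probability bounded below in terms of the shapes only.
\end{lemma}

Pinning vertices preserves the bound for $\cO$, and deleting edges preserves the bound for $\cO^*$.

\begin{proof}
For a rectangle $\mathcal R$, let $\psi_{\mathcal R}$ be the FK measure with the two vertical sides wired together and the horizontal sides free. Let $H(\mathcal R)$ be the event of an open horizontal crossing. We claim that
\begin{equation}\label{eq:fourarc}
c\le\psi_{\mathcal R}(H(\mathcal R))\le1-c,
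\end{equation}
where $c$ depends only on a bound for the aspect ratio. The same then holds with the two directions exchanged.

Extend $\mathcal R$ to the right by a square, and wire only the left side. By admissibility and Lemma~\ref{lem:SLE}(1), the interface goes beyond $\mathcal R$ with probability at least $c$, and then $H(\mathcal R)$ occurs. The boundary condition induced on $\mathcal R$ is dominated by that of $\psi_{\mathcal R}$. This gives the lower bound. Next, extend $\mathcal R$ upwards, and wire everything except the bottom side. With probability at least $c$ the interface goes beyond $\mathcal R$, and then $H(\mathcal R)$ fails. Now the induced boundary condition dominates that of $\psi_{\mathcal R}$. This gives the upper bound.

It is known that \eqref{eq:fourarc} implies the lemma (see~\cite[Proposition 2.10]{DGP}); here is an argument. Form $\mathcal R'$ by adding squares $S_-$ and $S_+$ to the left and right of $\mathcal R$. Under $\psi_{\mathcal R'}$, the event $H(\mathcal R)$ has probability at least $c$. Given the edges outside $S_\pm$, the event $H(S_\pm)$ fails with probability at least $c$. If both fail, the cluster of the wired sides does not reach $\mathcal R$, and given this cluster the rest is a free measure on a subgraph of $\mathcal R'$. Hence $\phi^\fr_{\mathcal R'}(H(\mathcal R))\ge c^3$. The same argument with primal and dual exchanged bounds dual crossings under $\phi^+_{\mathcal R'}$. Circuits are obtained from four rectangles by FKG, and the polynomial bound from disjoint dyadic annuli.
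\end{proof}

Let $A=\{z_1,\dots,z_n\}$ and $z_j^a\to z_j$. In lattice quantities, $z_j$ stands for $z_j^a$, except as the center of a square. Put $m_r(z_j)=\la\sigma_{z_j}\ra^+_{\Lambda_r(z_j)}$. If the squares $\Lambda_r(z_j)$ are disjoint and lie in the graph, conditioning on the spins on their boundaries gives
\begin{equation}\label{eq:local}
\la\sigma_A\ra=\la X\ra,\qquad |X|\le\prod_jm_r(z_j).
\end{equation}
The function $X$ of these spins does not depend on the outer boundary condition, and it is even under a global spin flip if $n$ is even. In the next lemma, $\la\cdot\ra^+_V$ is the model in which every spin outside the finite set $V$ is pinned.

\begin{lemma}\label{lem:mix}
Let $0<r<R$ and $\epsilon=C(r/R)^c$.
\begin{enumerate}
\item[(1)] We have $m_R(z)\le m_r(z)\le C(R/r)\,m_R(z)$. On any graph containing $\Lambda_{2r}(z)$, the event $\{z\lr\partial\Lambda_r(z)\}$ has probability at least $c\,m_r(z)$.
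\item[(2)] Suppose that a path of vertices outside $V$ crosses $\Lambda_R(w)\setminus\Lambda_r(w)$. If $A\cap\Lambda_R(w)=\emptyset$, then
\[
\la\sigma_A\ra^+_V\ge(1-\epsilon)\la\sigma_A\ra^+_{V\setminus\Lambda_r(w)} .
\]
The same holds for the probability that a set disjoint from $\Lambda_R(w)$ is connected to $\gh$. If $x\in\Lambda_r(w)$, then $\la\sigma_x\ra^+_V\ge(1-\epsilon)\la\sigma_x\ra^+_{V\cap\Lambda_R(w)}$.
\item[(3)] If $\Lambda_R(w)$ and the squares $\Lambda_\rho(z_j)$ are disjoint, then for every finite subgraph $G$,
\[
\la\sigma_A\ra^\fr_G\le\la\sigma_A\ra^\fr_{G\setminus\Lambda_r(w)}+\epsilon\prod_jm_\rho(z_j).
\]
\end{enumerate}
The threshold on $a$ does not depend on $V$ or $G$.
\end{lemma}

\begin{proof}
(1) Under $\phi^+_{\Lambda_R(z)}$, with probability at least $c(R/r)$, the outermost open circuit in $\Lambda_r(z)\setminus\Lambda_{r/2}(z)$ exists and is connected to $\gh$. Given the edges outside it, $z$ is connected to it with probability at least $m_r(z)$. For the second claim, use the outermost circuit in $\Lambda_{2r}(z)\setminus\Lambda_r(z)$.

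(2) The event $\cO_{r,R}(w)$ has probability at least $1-\epsilon$, and any such circuit contains a pinned vertex. Condition on the innermost circuit for the first two claims, and on the outermost one for the last. Then use monotonicity in the set of pinned spins.

(3) On $\cO^*_{r,R}(w)$, condition on the innermost dual circuit. Outside it we have a free measure on a subgraph of $G\setminus\Lambda_r(w)$. The complementary event has probability at most $\epsilon$. Given it, $\cF_A$ requires $z_j\lr\partial\Lambda_\rho(z_j)$ for every $j$, which has probability at most $\prod_jm_\rho(z_j)$.
\end{proof}

For $b$ equal to $+$, $\fr$ or an arc $W$, we define
\[
f^a(P,b;A):=\frac{\mu^b_P(\sigma_A)}{\prod_j\pi^a(z_j)},\qquad
v^a_s(P):=\phi^+_P\big(\Lambda_s(z)\lr\gh\big).
\]
By \eqref{eq:local} and Lemma~\ref{lem:mix}(1), $f^a$ is bounded as $a\to0$, in terms of $A$ and $\dist(A,\partial P)$.

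\section{Boundary arcs and interfaces}\label{sec:arcs}
\subsection{The influence of a short arc}

We first insert a free arc into a pinned boundary.

\begin{lemma}\label{lem:wired}
Let $K=\bigcup_{j\le n}\Lambda_r(z_j)$, and suppose that for some $R>r$ the squares $\Lambda_R(z_j)$ are disjoint and contained in $P$. Let $I_1,\dots,I_N$ be disjoint closed arcs of $\partial P$, and let $W_i$ be the arc complementary to $I_i$. Let $\Delta_i$ be the total variation distance between the laws of the spins in $K$ under $\mu^+_P$ and $\mu_P^{W_i}$. Then
\[
\sum_{i=1}^N\Delta_i\le C(n,R/r).
\]
\end{lemma}

\begin{proof}
For $Y\subset\partial P^a$, let $w(Y)$ be the logarithm of the probability that $\sigma\equiv+$ on $K$ when $Y$ is pinned. Write $\partial=\partial P^a$, and identify $I_i$ with the set of boundary vertices not pinned in $\mu^{W_i}_P$.

The measure $\mu^+_P$ is $\mu_P^{W_i}$ conditioned on $\sigma\equiv+$ on $I_i$. By FKG, the density of its marginal on $K$ is increasing. Its maximum is therefore attained at $\sigma\equiv+$, where it equals $e^{w(\partial)-w(\partial\setminus I_i)}$. If a density is at most $M$, the total variation distance is at most $1-1/M$. Hence $\Delta_i\le w(\partial)-w(\partial\setminus I_i)$.

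Enumerate the vertices of $K$ as $x_1,x_2,\dots$. In a boundary field $h\ge0$, the logarithm of the probability that $\sigma\equiv+$ on $K$ is $\sum_k\log\frac{1+M_k(h)}2$, where $M_k$ is the magnetization at $x_k$ when $x_1,\dots,x_{k-1}$ are pinned. Each $M_k$ is increasing in $h$, so by \eqref{eq:GHS} all second derivatives of this sum are nonpositive. Sending fields to infinity, we see that the gain in $w$ from pinning $I_i$ decreases when more of the rest of the boundary is pinned. Thus
\[
\sum_i\Delta_i\le\sum_i\Big[w\Big(\partial\setminus\bigcup_{k<i}I_k\Big)-w\Big(\partial\setminus\bigcup_{k\le i}I_k\Big)\Big]\le w(\partial)-w(\emptyset).
\]

Let $\alpha_j=\mu^+_{\Lambda_R(z_j)}(\sigma\equiv+\text{ on }\Lambda_r(z_j))$. Then $e^{w(\partial)}\le\prod_j\alpha_j$. Under $\mu^\fr_P$, a circuit of plus spins surrounds $\Lambda_r(z_j)$ inside $\Lambda_R(z_j)$ with probability at least $c(R/r)/2$, by Lemma~\ref{lem:RSW}. Conditioning on the outermost one and using FKG gives $e^{w(\emptyset)}\ge\prod_j(c(R/r)\alpha_j/2)$.
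\end{proof}

Connection to the boundary is not a function of the spins in $K$, so it needs an extra step.

\begin{lemma}\label{lem:wiredcross}
In Lemma~\ref{lem:wired}, let $n=1$, $z_1=z$ and $s<r$. For every $k\ge1$,
\[
0\le v^a_s(P)-\phi^{W_i}_P(\Lambda_s(z)\lr\gh)\le5k\Delta_i+(1-c)^k,\qquad c=c(r/s).
\]
\end{lemma}

\begin{proof}
Write $\phi'=\phi^+_P$, $\phi=\phi_P^{W_i}$ and $E=\{\Lambda_s(z)\lr\gh\}$. We use the same symbols for the Edwards--Sokal couplings. Let $\zeta$ be the edge configuration in $K$. Given the spins, $\zeta$ is sampled by the same local rule in both models. So the joint laws of $\zeta$ and the spins in $K$ are also at distance $\Delta_i$.

Let $\mathcal C(\zeta)$ be the set of clusters of $\zeta$ that meet both $\Lambda_s(z)$ and $\partial K$. Reveal the clusters of $\zeta$ meeting $\partial K$ one at a time. At each stage the unrevealed edges are dominated by $\phi^+_K$, under which $\cO^*_{s,r}(z)$ has probability at least $c$. Hence $\phi(|\mathcal C|>k)\le(1-c)^k$.

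Given $\zeta$, couple the two measures monotonically. If $E$ holds only for the larger configuration, then some $C\in\mathcal C(\zeta)$ is connected to $\gh$ only in the larger configuration. With $\sigma(C)$ denoting the spin of $C$, this gives
\[
\phi'(E\,|\,\zeta)-\phi(E\,|\,\zeta)\le\sum_{C\in\mathcal C(\zeta)}\big[\phi'(\sigma(C)\,|\,\zeta)-\phi(\sigma(C)\,|\,\zeta)\big].
\]
Set $Y=\mathbf 1_{\{|\mathcal C|\le k\}}\sum_C\sigma(C)$, so that $|Y|\le k$. Averaging over $\zeta$ under $\phi$ yields
\[
\phi'(E)-\phi(E)\le\Delta_i+(1-c)^k+2k\Delta_i+\phi'(Y)-\phi(Y).
\]
The last difference is at most $2k\Delta_i$.
\end{proof}

We now insert a pinned arc into a free boundary. Its influence on even observables is at most the square of a connection probability.

\begin{lemma}\label{lem:free}
Suppose that $\dist(z_j,\partial P)\ge\rho$ and $\dist(z_j,z_k)\ge\rho$ for $j\neq k$. Let $X$ be an even function of the spins in $K=\bigcup_{j\le n}\Lambda_{\rho/40}(z_j)$, possibly depending on $a$, with $|X|\le1$. For every arc $W$,
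\[
\limsup_{a\to0}|\mu^W_P(X)-\mu_P^\fr(X)|\le C(n)\sum_j\hm(z_j,W).
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu^\fr_P$. Let $\nu$ be $\mu$ conditioned on all spins of $W$ being equal, and let $\sigma(W)$ be their common value. Since $X$ is even, $\mu^W_P(X)=\nu(X)$. For a configuration $\tau$ on $K$, put
\[
u_\pm(\tau)=\frac{\mu(\sigma\equiv\pm\text{ on }W\mid\sigma|_K=\tau)}{\mu(\sigma\equiv+\text{ on }W)} .
\]
The density of $\nu$ with respect to $\mu$ on $K$ is $(u_++u_-)/2$.

Let $\Sigma=\sum_{x\in W}\sigma_x$. Apply \eqref{eq:DSS} with $h=t\mathbf 1_W$ and $g=\tau\cdot\infty$ on $K$, and sum over $o\in W$. This gives
\[
\frac{d}{dt}\log\big[\mu(e^{t\Sigma}\,|\,\tau)\,\mu(e^{-t\Sigma}\,|\,\tau)\big]\le\frac{d}{dt}\log\big[\mu(e^{t\Sigma})\,\mu(e^{-t\Sigma})\big],\qquad t\ge0.
\]
Integrating over $t\in[0,\infty)$, we get $u_+u_-\le1$. Moreover,
\[
\frac{|u_+-u_-|}{u_++u_-}=|\nu(\sigma(W)\,|\,\tau)|\le q:=\nu(\sigma(W)\,|\,\sigma\equiv+\text{ on }K).
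\]
So the density is at most $(1-q^2)^{-1/2}$, and $|\nu(X)-\mu(X)|\le2q^2$.

The number $q$ is the probability that $W\lr K$ in the FK model where $W$ and $K$ are each contracted to a vertex. This event implies $W\lr K'$, where $K'=\bigcup_j\Lambda_{\rho/20}(z_j)$. Given the edges outside $K'$, dual circuits separate $K$ from $\partial K'$ with probability at least $c^n$. Outside the innermost such circuits, the measure is dominated by $\phi^W_P$. Hence $q\le c^{-n}\phi^W_P(W\lr K')$.

If $W\lr K'$, then $\gamma^a$ meets $K'$ or some $z_j$ lies on the side of $W$. If $\gamma$ meets $\Lambda_{\rho/20}(z_j)$, then $\rad(z_j,U_{z_j})\le\frac12\rad(z_j,P)$ by Koebe's theorem. Admissibility and Lemma~\ref{lem:SLE} now give $\limsup q\le C(n)\sum_j\hm(z_j,W)^{1/2}$.
\end{proof}

\subsection{Cutting along the interface}

Fix $(P,W)$ and $A\subset P$. By Skorokhod's theorem we may assume that $\gamma^a\to\gamma$ almost surely. For each bubble $U$ meeting $A$, choose polygons $Q_U^{\rm in}\Subset U\Subset Q_U^{\rm out}$ whose closures contain no point of $A\setminus U$, with $A\cap U\subset Q_U^{\rm in}$. Define
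\[
(Q^\uparrow_U,Q^\downarrow_U)=
\begin{cases}(Q_U^{\rm in},Q_U^{\rm out})&\text{if }b(U)=+,\\ (Q_U^{\rm out},Q_U^{\rm in})&\text{if }b(U)=\fr.\end{cases}
\]
Let $X^a=\phi^W_P(\cF_A\,|\,\gamma^a)/\prod_j\pi^a(z_j)$, so that $\E X^a=f^a(P,W;A)$.

\begin{lemma}\label{lem:cut}
The variables $X^a$ are uniformly integrable as $a\to0$. Almost surely, for every choice of the polygons,
\[
\prod_Uf^a(Q_U^\downarrow,b(U);A\cap U)-o(1)\le X^a\le\prod_Uf^a(Q_U^\uparrow,b(U);A\cap U)+o(1).
\]
If $b(U)=+$ and $\Lambda_s(z)\subset Q^{\rm in}_U$, then
\[
v_s^a(Q_U^{\rm out})-o(1)\le\phi^W_P(\Lambda_s(z)\lr\gh\,|\,\gamma^a)\le v^a_s(Q^{\rm in}_U).
\]
\end{lemma}

\begin{proof}
The interface cannot cross an open circuit. By FKG and Lemma~\ref{lem:RSW},
\[
\E[X^a;\dist(\gamma^a,A)<\eta]\le C(P,A)\,\eta^c f^a(P,W;A).
\]
On the complementary event, $X^a\le C(P,A,\eta)$ by \eqref{eq:local}. This proves uniform integrability.

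Given $\gamma^a$, the two sides are independent. On the side of $W$ we have the model $\la\cdot\ra^+_V$, where $V$ is the set of vertices on that side that are neither touched by $\gamma^a$ nor in $W$. On the other side we have the free model on a graph $G$. No edge of $G$, and no edge between two vertices of $V$, is crossed by $\gamma^a$. For small $a$, each $Q^{\rm in}_U$ avoids $\gamma^a$ and lies on the side indicated by $b(U)$, since winding numbers converge. The bounds involving $Q_U^{\rm in}$ follow by monotonicity.

For the bounds involving $Q_U^{\rm out}$, the difficulty is that $\gamma^a$ may fail to close a bubble that $\gamma$ closes. We show that only finitely many gaps matter. Call $A\cap U$, or $\Lambda_s(z)$, the \emph{target}. Let $\eta$ be a tenth of the distance from $\partial U$ to the union of the target and $\partial Q_U^{\rm out}$. Cut $\gamma$ and $\partial P$ into finitely many compact sub-arcs of diameter less than $\eta$. There is $\eta'\in(0,\eta)$ such that any two of these sub-arcs at distance less than $\eta'$ intersect. Choose points $y_1,\dots,y_k$ that cut the Jordan curve $\partial U$ into arcs of diameter less than $\eta'$. Choose a sub-arc $\ell_i\ni y_i$ and a point $w_i\in\ell_i\cap\ell_{i+1}$, with cyclic indices.

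Following each $\ell_i$ from $w_{i-1}$ to $w_i$ gives a closed curve within $3\eta$ of a parametrization of $\partial U$. It therefore lies in $Q_U^{\rm out}$ and winds once around the target. Replace the $\ell_i$ by the corresponding sub-arcs of $\gamma^a$, or of $\partial P^a$ pushed outwards by $a/4$, and join them by short segments near the $w_i$. For small $a$ the new curve has the same two properties. Hence, for every $r>0$ and all small $a$, each path in $V$ or $G$ from the target to the boundary of $Q_U^{\rm out}$ meets $\bigcup_i\Lambda_r(w_i)$. The points $w_i$ do not depend on $r$.

Do this for every bubble meeting $A$. On the side of $W$, pin the spins in the squares $\Lambda_r(w_i)$. The component of unpinned vertices containing a point of $A\cap U$ then lies in $Q_U^{\rm out}$. By Griffiths' inequalities, the correlation is now at least $\prod_{b(U)=+}\la\sigma_{A\cap U}\ra^+_{Q_U^{\rm out}}$. Each $w_i$ is within $o(1)$ of a pinned vertex that is joined to infinity through pinned vertices. So Lemma~\ref{lem:mix}(2) shows that the pinning multiplied the correlation by $1+O(r^c)$. The same argument applies to $\{\Lambda_s(z)\lr\gh\}$.

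On the free side, delete the squares. Points of different bubbles are then in different components, each inside its own $Q^{\rm out}_U$. So the correlation is now at most $\prod_{b(U)=\fr}\la\sigma_{A\cap U}\ra^\fr_{Q_U^{\rm out}}$. By Lemma~\ref{lem:mix}(1) and (3), the deletion lowered the normalized correlation by $O(r^c)$. Let $a\to0$ and then $r\to0$.
\end{proof}

\section{Quenched spin correlations}\label{sec:quenched}
\subsection{One-arm event coupling}

The next lemma is a version, for admissible couplings, of the coupling in~\cite[Lemma 3.1]{CF} and~\cite[Lemma 2.1]{Camia}. It uses crossing estimates only at macroscopic scales.

\begin{lemma}\label{lem:coupling}
Let $P$ and $P'$ contain $\Lambda_r(z)$, and let $s<r/8$. Then
\[
\bigg|\frac{\la\sigma_z\ra^+_P}{\la\sigma_z\ra^+_{P'}}\cdot\frac{v^a_s(P')}{v^a_s(P)}-1\bigg|\le C(s/r)^c .
\]
\end{lemma}

\begin{proof}
Let $E=\{\Lambda_s(z)\lr\gh\}$. We couple $\omega\sim\phi^+_P(\cdot\,|\,E)$, $\omega'\sim\phi^+_{P'}(\cdot\,|\,E)$ and $\omega_0\sim\phi^\fr_{\Lambda_r(z)}$. First sample $\omega$ and $\omega'$ outside $\Lambda_r(z)$. Then reveal edges from the outside in, using a common uniform variable for each edge. Stop when the outermost $\omega_0$-open circuit $\Gamma$ around $\Lambda_s(z)$ and all edges outside it are revealed. If there is no such circuit, stop when all edges outside $\Lambda_s(z)$ are revealed. Since $E$ is increasing, FKG gives $\omega,\omega'\ge\omega_0$ at every step.

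If $\Gamma$ exists, it is open and connected to $\gh$ in both $\omega$ and $\omega'$. Inside it, both have the wired law conditioned on $\Lambda_s(z)\lr\Gamma$. So $\{z\lr\gh\}$ has the same conditional probability in the two configurations. The circuit fails to exist with probability at most $C(s/r)^c$. In that case $E$ is already decided, and $\{z\lr\gh\}$ has conditional probability at most $m_s(z)$. Therefore
\[
\bigg|\frac{\la\sigma_z\ra^+_P}{v^a_s(P)}-\frac{\la\sigma_z\ra^+_{P'}}{v^a_s(P')}\bigg|\le C(s/r)^c\,m_s(z).
\]
Finally, $E\cap\cO_{s,2s}(z)\cap\{z\lr\partial\Lambda_{2s}(z)\}$ implies $z\lr\gh$. By FKG and Lemma~\ref{lem:mix}(1), both ratios on the left are at least $c\,m_s(z)$.
\end{proof}

\subsection{The one-point function}

Fix $z$. Call $s>0$ \emph{regular} if, for every marked polygon $(P,W)$ containing $z$, it is not an atom of $D_P$, of $\dist(z,\gamma)$, or of the law of $D_{U_z}$ averaged over $\gamma$. All but countably many $s$ are regular. Put $V_s(U)=\PP[D_U\le s]$. For regular $s$, we have $v^a_s(P)\to V_s(P)$ in the pure model. Moreover, almost surely $V_s(Q)\to V_s(U_z)$ as polygons $Q$ converge to $U_z$.

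\begin{proposition}\label{prop:cross}
For regular $s$ and every polygon $P\ni z$, we have $v^a_s(P)\to V_s(P)$.
\end{proposition}

\begin{proof}
Fix a large open square $\mathcal Q\ni z$, and set
\[
h(P)=\limsup_{a\to0}|v^a_s(P)-V_s(P)|,\qquad S=\sup_{z\in P\Subset\mathcal Q}h(P)\le1 .
\]
Suppose that $S>0$. Assume that $\partial P$ has a point $w$ within distance $\rho$ of $\Lambda_s(z)$. Then $\cO_{2\rho,s/2}(w)$ implies $\Lambda_s(z)\lr\gh$. So $v^a_s(P)\ge1-C(\rho/s)^c$, both for our couplings and for the pure model. We can therefore fix $\rho>0$ such that $h(P)\le S/2$ whenever $\dist(z,\partial P)<s+\rho$. In the rest of the proof, constants depend on $s,\rho,\mathcal Q$, but not on $P$ or $N$.

For large $N$, choose $P$ with $h(P)\ge S-1/N$. Then $\dist(z,\partial P)\ge s+\rho$. Take $N$ disjoint arcs whose harmonic measures from $z$ lie in $[\frac1{2N},\frac1N]$. Apply Lemma~\ref{lem:wired}, with $r=s+\rho/3$ and $R=s+2\rho/3$, to our couplings and to the pure model. For each small $a$, some arc has $\Delta_i\le C/N$ in both. Pass to a subsequence that realizes $h(P)$ and along which this arc is fixed. Let $W$ be its complement. Lemma~\ref{lem:wiredcross}, with $k$ of order $\log N$, gives in both models
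\begin{equation}\label{eq:a1}
|v^a_s(P)-\phi^W_P(\Lambda_s(z)\lr\gh)|\le CN^{-1}\log N .
\end{equation}

Define $V_\gamma=1$ if $\dist(z,\gamma)<s$. Otherwise, let $V_\gamma=V_s(U_z)$ if $b(U_z)=+$, and $V_\gamma=0$ if $b(U_z)=\fr$. In the first and last cases, $\phi^W_P(\Lambda_s(z)\lr\gh\,|\,\gamma^a)=V_\gamma$ for small $a$. In the remaining case we use Lemma~\ref{lem:cut} and let $Q^{\rm in}$ and $Q^{\rm out}$ converge to $U_z$. These polygons are eventually relatively compact in $\mathcal Q$, so the error is at most $S$. Thus
\begin{equation}\label{eq:a2}
\limsup_{a\to0}|\phi^W_P(\Lambda_s(z)\lr\gh)-\E V_\gamma|\le S\,\PP[\dist(z,\gamma)>s]\le S(1-cN^{-1/2}),
\end{equation}
where the last step uses Lemma~\ref{lem:SLE}(1).

For the pure model, \eqref{eq:a2} holds with $0$ in place of $S$. Together with \eqref{eq:a1}, this gives $|\E V_\gamma-V_s(P)|\le CN^{-1}\log N$. Combining the three bounds,
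\[
S-N^{-1}\le h(P)\le S(1-cN^{-1/2})+CN^{-1}\log N .
\]
This is impossible for large $N$. Hence $S=0$, and $\mathcal Q$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det} for $n=1$ and bounded $\Omega$]
The case $b=\fr$ is trivial. Let $P,P'\ni z$ be polygons. By Proposition~\ref{prop:cross}, for regular $s$ the ratio $v^a_s(P)/v^a_s(P')$ has the same limit as in the pure model. This limit is positive and finite by Lemma~\ref{lem:RSW}. Apply Lemma~\ref{lem:coupling} to both models and let $s\to0$. With Theorem~\ref{thm:pure}(2), we obtain
\[
\frac{\la\sigma_z\ra^+_P}{\la\sigma_z\ra^+_{P'}}\longrightarrow\bigg(\frac{\rad(z,P')}{\rad(z,P)}\bigg)^{1/8}.
\]
Now approximate $\Omega$ and $B_1(z^a)$ by polygons from both sides, and use monotonicity.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:quenched} and~\ref{thm:det}}

We argue by induction on $n$. Fix $A$ with $n\ge2$ points, and suppose that $f^a(P,b;A')\to F^b_P(A')$ for all polygons and all $A'\subsetneq A$. Fix a large open square $\mathcal Q\supset A$, and let $r_0$ be a third of the smallest distance between points of $A$. Constants may now depend on $A$ and $\mathcal Q$. For $A\subset P\Subset\mathcal Q$ and $b\in\{+,\fr\}$, set
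\[
h(P,b)=\limsup_{a\to0}|f^a(P,b;A)-F^b_P(A)|,\qquad S=\sup_{P,b}\frac{h(P,b)}{F^b_P(A)+1}.
\]

\begin{lemma}\label{lem:near}
We have $S<\infty$. Moreover, $h(P,b)\le Cd^c\,(F^b_P(A)+1)$ when $d=\dist(A,\partial P)$ is small.
\end{lemma}

\begin{proof}
When $d$ is bounded below, $f^a$ and $F$ are bounded. So it suffices to prove the second claim. Suppose that $d=\dist(z_1,\partial P)$.

Let $b=+$ and $r=\sqrt d$. Pinning the spins in $\Lambda_{2r}(z_1)\setminus\Lambda_r(z_1)$ increases the correlation and makes it factorize. Apply Lemma~\ref{lem:mix}(2) around $z_1$, with radii $(2d,r)$ for one factor and $(2r,r_0)$ for the other. Together with Griffiths' inequality, this gives
\[
1\le\frac{\la\sigma_A\ra^+_P}{\la\sigma_{z_1}\ra^+_P\,\la\sigma_{A\setminus z_1}\ra^+_P}\le1+Cd^c .
\]
The same holds in the pure model. After normalization, the denominator has the same limit in both models, by induction. Hence $h(P,+)\le Cd^cF^+_P(A)$.

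Let $b=\fr$. Take a rectangle $\mathcal R$ between $\Lambda_{r_0/2}(z_1)$ and $\Lambda_{r_0}(z_1)$. The exterior of $P$ is connected, unbounded, and meets $\Lambda_{2d}(z_1)$. So we can remove from $\mathcal R$ a thin polygonal channel that runs outside $\overline P$ from $\partial\mathcal R$ to $\Lambda_{2d}(z_1)$. This leaves a polygon $Q$ containing the part of $P$ inside $\mathcal R$. Let $W=\partial Q\cap\partial\mathcal R$. Pinning spins and adding edges gives
\[
\la\sigma_A\ra^\fr_P\le\mu^W_Q(\sigma_{z_1})\prod_{j\ge2}m_{r_0}(z_j).
\]
By Lemma~\ref{lem:cut} and the case $n=1$, the quantity $f^a(Q,W;z_1)$ converges to the left side of \eqref{eq:dob} for $(Q,W)$. We have $\rad(z_1,Q)\ge d$, and Beurling's estimate gives $\hm(z_1,W)\le Cd^{1/2}$ in $Q$. Therefore
\[
\limsup_{a\to0}f^a(P,\fr;A)\le Cd^{-1/8}d^{1/4}.
\]
The same bound holds for the pure model, so $h(P,\fr)\le Cd^{1/8}$.
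\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Suppose that $S>0$. By Lemma~\ref{lem:near}, we can fix $\rho\in(0,r_0)$ such that
\begin{equation}\label{eq:b0}
h(P,b)\le\tfrac12S\,(F^b_P(A)+1)\qquad\text{whenever }\dist(A,\partial P)<\rho .
\end{equation}
Constants may now also depend on $\rho$ and $S$. For large $N$, choose $(P,b)$ with $h(P,b)\ge(S-1/N)(F+1)$, where $F=F^b_P(A)$. Then $\dist(A,\partial P)\ge\rho$, and so $F\le C$. If $b=\fr$, then $n$ is even, since otherwise $h(P,b)=0$.

Take $N$ disjoint arcs, each of mass in $[\frac1{2N},\frac1N]$ for the measure $\frac1n\sum_j\hm(z_j,\cdot)$. Each arc has harmonic measure at most $n/N$ from every $z_j$, and at least $\frac1{2N}$ from some $z_j$. If $b=\fr$, let $W$ be any of these arcs and apply Lemma~\ref{lem:free}. If $b=+$, apply Lemma~\ref{lem:wired} with $r=\rho/40$ and $R=\rho/2$. In that case, let $W$ be the complement of an arc with $\Delta_i\le C/N$ both for our couplings and for the pure model. As before, we pass to a subsequence that realizes $h(P,b)$ and along which $W$ is fixed. By \eqref{eq:local} and Lemma~\ref{lem:mix}(1), in both models
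\begin{equation}\label{eq:b1}
\limsup_{a\to0}|f^a(P,b;A)-f^a(P,W;A)|\le C/N .
\end{equation}

Let $F_\gamma=\prod_UF^{b(U)}_U(A\cap U)$. Apply Lemma~\ref{lem:cut} and let the polygons converge to the bubbles. If $A$ is not contained in one bubble, then $X^a\to F_\gamma$ by induction. If it is, then $\limsup|X^a-F_\gamma|\le S(F_\gamma+1)$. By \eqref{eq:b0}, we may replace $S$ here by $S/2$ when $\dist(\gamma,A)<\rho$. This last event has probability at least $cN^{-1/2}$ by Lemma~\ref{lem:SLE}(1). Uniform integrability now gives
\begin{equation}\label{eq:b2}
\limsup_{a\to0}|f^a(P,W;A)-\E F_\gamma|\le S\big(\E F_\gamma+1-cN^{-1/2}\big).
\end{equation}
For the pure model, Lemma~\ref{lem:cut} gives $f^a(P,W;A)\to\E F_\gamma$. With \eqref{eq:b1}, it follows that $|\E F_\gamma-F|\le C/N$. Therefore
\[
(S-1/N)(F+1)\le h(P,b)\le S(F+1)-cSN^{-1/2}+C/N,
\]
which is impossible for large $N$. Thus $S=0$, and the induction is complete for polygons.

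For a Jordan domain, approximate by polygons from both sides and use Griffiths' inequalities. For $\Omega=\C$, the correlation lies between the free and plus correlations in $B_M(0)$. Let $a\to0$ and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quenched}]
There are countably many marked polygons with rational coordinates. By (SLE), every sequence of meshes therefore has a subsequence along which the couplings are almost surely admissible. Fix such a realization. Theorem~\ref{thm:det} applies to every convergent sequence of vertices, including sequences chosen after seeing the couplings. Since $\mathcal K$ is compact and $F^b_\Omega$ is continuous, the maximum tends to $0$ along the subsequence. This proves convergence in probability.
\end{proof}

\section{Disorder moments and the magnetization field}\label{sec:avg}
\subsection{Proof of Theorem~\ref{thm:moments}}

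Taking a moment biases the couplings near the marked points, so convergence in probability is not enough. We show that the biased couplings are still admissible.

\begin{lemma}\label{lem:modify}
Consider admissible couplings, and points $z_1,\dots,z_n$ whose coordinates are not in $T$. If the couplings are changed arbitrarily within distance $o(1)$ of these points, they remain admissible.
\end{lemma}

\begin{proof}
Fix $(P,W)$. No $z_j$ lies on $\partial P$, and we may ignore those outside $P$. Fix a small $r$ and let $\eta<r$. Let $\omega_0$ have the law $\phi^W_P$ on the graph from which the squares $\Lambda_\eta(z_j)$ have been deleted. For small $a$, it is dominated by both the original and the modified measure.

Couple the three configurations monotonically, revealing edges outwards from the squares until the innermost $\omega_0$-open circuit around each of them is found. With probability at least $1-nC(\eta/r)^c$, these circuits lie in the squares $\Lambda_r(z_j)$. They are open in all three configurations. Outside them, the original and the modified model have the same conditional law, and we make them equal. The two interfaces then coincide. Let $\eta\to0$.
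\end{proof}

\begin{lemma}\label{lem:double}
For all large $R$, we have $\vartheta_p(2R)\ge c(p)\,\vartheta_p(R)$.
\end{lemma}

\begin{proof}
Let $Z_R$ be the probability, under $\phi^+_{B_{2R}(0)}$ on $\Z^2$, that an open circuit around $0$ in $B_R(0)\setminus B_{R/2}(0)$ is connected to $\gh$. As in Lemma~\ref{lem:mix}(1), we have $\pi^1_{2R}(0)\ge Z_R\,\pi^1_R(0)$. Both factors increase with the couplings. So the Harris inequality for the product measure $\bP$ gives $\vartheta_p(2R)\ge\bE[Z_R^p]\,\vartheta_p(R)$. Applying Lemma~\ref{lem:RSW} along almost surely admissible subsequences gives $\liminf_R\bE[Z_R^p]\ge c^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Choose $\rho$ so small that the closed discs of radius $\rho$ about the $z_j$ are disjoint and lie in $\Omega$. Set
\[
w_a=\prod_j\pi^a_\rho(z_j^a),\qquad \mathcal R_a=\frac{\la\sigma_A\ra^b_\Omega}{w_a}\in[0,1],\qquad
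d\widehat\bP_a=\frac{w_a^p}{\vartheta_p(\rho/a)^n}\,d\bP .
\]
The factors of $w_a$ are independent, so $\widehat\bP_a$ is a probability measure. For admissible couplings, Theorem~\ref{thm:det} gives $\pi^a_\rho(z_j^a)/\pi^a(z_j^a)\to\rho^{-1/8}$, and hence $\mathcal R_a\to\rho^{n/8}F^b_\Omega(A)$. We claim that this convergence also holds in $\widehat\bP_a$-probability.

Choose $T$ avoiding the coordinates of the $z_j$, and enumerate the corresponding marked polygons. Let $\Theta_a(J)=\sum_k2^{-k}d_k$, where $d_k$ is the Prokhorov distance between the law of $\gamma^a$ in the $k$-th polygon and that of $\SLE_{16/3}$. By (SLE), $\Theta_a\to0$ in $\bP$-probability.

Sample $J$ from $\widehat\bP_a$. For $\eta<\rho$, form $J'$ by replacing the couplings in the discs $B_\eta(z_j^a)$ with fresh samples from the original law. We have $w_a\le\prod_j\pi^a_\eta(z_j^a)$, and the right side depends only on the replaced couplings. So the law of $J'$ has density at most
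\[
\big(\vartheta_p(\eta/a)/\vartheta_p(\rho/a)\big)^n\le C(\eta)
\]
with respect to $\bP$, by Lemma~\ref{lem:double}. Hence $\Theta_a(J')\to0$ in probability for each fixed $\eta$. The same is then true if $\eta=\eta_a\to0$ slowly enough.

Realize the pairs $(J,J')$ independently for different meshes. By Borel--Cantelli, every sequence of meshes has a subsequence along which $J'$ is almost surely admissible. By Lemma~\ref{lem:modify}, so is $J$. This proves the claim.

Since $\mathcal R_a$ is bounded, the claim gives
\begin{equation}\label{eq:Lp}
\bE\Big|\big(\la\sigma_A\ra^b_\Omega\big)^p-\big(\rho^{n/8}F^b_\Omega(A)\,w_a\big)^p\Big|=o\big(\vartheta_p(\rho/a)^n\big).
\end{equation}
Take $n=1$, $z_1^a=0$, $b=+$ and $\Omega=B_1(0)$. Then \eqref{eq:Lp} gives $\vartheta_p(1/a)/\vartheta_p(\rho/a)\to\rho^{p/8}$ for every $\rho<1$, which is the first assertion. Inserting this into \eqref{eq:Lp} proves the second.
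\end{proof}

\subsection{Proof of Theorem~\ref{thm:field}}

By Theorem~\ref{thm:moments}, $\vartheta$ is regularly varying with index $-1/8$. Since also $\vartheta\le1$, Potter's bound~\cite[Theorem 1.5.6]{BGT} gives
\begin{equation}\label{eq:potter}
\vartheta(tR)\le Ct^{-1/4}\vartheta(R)\qquad\text{for all }0<t\le1\text{ and all large }R .
\end{equation}
Let $z^a$ be the vertex nearest to $z$, and drop $b$ and $\Omega$ from the notation. Then
\[
\la\Phi^a(g)^n\ra=\int\frac{\la\sigma_{z_1^a}\cdots\sigma_{z_n^a}\ra}{\vartheta(1/a)^n}\prod_jg(z_j^a)\,dz_j .
\]

\emph{Nearby points.} Let $d_j$ be the minimum of $1$, $\dist(\operatorname{supp}g,\partial\Omega)$ and the distance from $z_j$ to the other points. The correlation is nonnegative and at most $\prod_j\pi^a_{d_j/10}(z^a_j)$, a product of independent factors. By \eqref{eq:potter}, the integrand has $L^1(\bP)$ norm at most $C\prod_jd_j^{-1/4}$.

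This function is integrable on bounded sets. Indeed, joining each point to its nearest neighbor gives a forest in which each edge is counted at most twice, and the points can be integrated out one leaf at a time. By Theorem~\ref{thm:moments}, $F$ obeys the same bound. It therefore suffices to prove convergence of the integral over the set $\mathcal D_\epsilon=\{\min_jd_j>\epsilon\}$, for each $\epsilon>0$.

\emph{Averaging of the local factors.} Let $\rho<\epsilon/10$ and $Y(z)=\pi^a_\rho(z^a)/\vartheta(\rho/a)$, so that $\bE Y(z)=1$. We use \eqref{eq:Lp} with $p=1$, the regular variation of $\vartheta$, and dominated convergence. They show that the integral over $\mathcal D_\epsilon$ differs by $o(1)$ in $L^1(\bP)$ from
\[
\Xi=\int_{\mathcal D_\epsilon}F(z_1,\dots,z_n)\prod_jY(z_j)\,g(z_j)\,dz_j .
\]
The mean of $\Xi$ is $\int_{\mathcal D_\epsilon}F\prod_jg(z_j)\,dz_j$.

The variables $Y(z)$ and $Y(z')$ are independent if $|z-z'|>3\rho$. Otherwise, shrinking both discs to radius $|z-z'|/10$ and using \eqref{eq:potter} gives
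\[
\bE[Y(z)Y(z')]\le C\big(|z-z'|/\rho\big)^{-1/2}.
\]
The integral of this bound over $\{z':|z-z'|\le3\rho\}$ is $O(\rho^2)$. For two tuples in $\mathcal D_\epsilon$, the pairs of points within distance $3\rho$ form a matching, and different pairs are independent. The covariance vanishes when the matching is empty. Hence $\operatorname{Var}\Xi\le C(\epsilon,n,g)\rho^2$. Letting $a\to0$, then $\rho\to0$, and finally $\epsilon\to0$ proves that the moments converge in $L^1(\bP)$.

\emph{Exponential moments.} All spin correlations are nonnegative, so $|\la\Phi^a(g)^n\ra|\le\la\Phi^a(|g|)^n\ra$. By \eqref{eq:GHS}, the second derivative of $t\mapsto\log\la e^{t\Phi^a(|g|)}\ra$ is nonincreasing for $t\ge0$. Thus
\[
\sum_{n\ge0}\frac{2^n}{n!}\,|\la\Phi^a(g)^n\ra|\le\exp\Big(2\la\Phi^a(|g|)\ra+2\la\Phi^a(|g|)^2\ra\Big),
\]
and the right side is tight under $\bP$. We may therefore pass to the limit term by term in the series for $\la e^{\Phi^a(g)}\ra$. This gives convergence of the Laplace functionals in probability.

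Finally, along subsequences, the quenched Laplace transform of $(\Phi^a(g_1),\dots,\Phi^a(g_k))$ converges almost surely at all rational points to that of $(\Phi(g_1),\dots,\Phi(g_k))$. This implies convergence of the laws. \qed

\end{document}
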